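\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\title{Tricanonical maps of ball quotients in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth compact quotient of the complex unit ball, of any dimension. We prove that $|mK_X|$ is base point free and defines a birational morphism for every $m\geq 3$. The number $3$ is the smallest one that gives birationality for all ball quotients. Moreover $mK_X$ is very ample for $m\geq 7$. No assumption is made on the arithmeticity, the volume or the injectivity radius. For compact quotients of the symmetric domain of $PU(p,q)$, we show that $|mK_X|$ is base point free whenever $m\geq 3+\log \min\{p,q\}$.
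\end{abstract}
\maketitle

\section{Introduction}

All varieties are defined over $\bC$, and subvarieties are closed and irreducible.

A \emph{ball quotient} is a compact manifold $X=\Gamma\backslash\mathbb{B}^n$, where $\mathbb{B}^n\subset \bC^n$ is the unit ball and $\Gamma\subset PU(1,n)$ is a torsion-free cocompact lattice. Sections of $mK_X$ are the automorphic forms of weight $m$ with respect to the Jacobian determinant. It is classical that forms of large weight embed $X$ into a projective space. One would like to know how large the weight has to be.

Denote by $\varphi_{m,X}$ the map given by $|mK_X|$, and by $r_s(X)$ the least positive integer $r$ such that $\varphi_{m,X}$ is birational onto its image for all $m\geq r$. Curves satisfy $r_s(X)\leq 3$, and surfaces are governed by the theorems of Bombieri \cite{Bom73} and Reider \cite{Rei88}. Koll\'ar \cite{Kol95} studied varieties of general type with large fundamental group. His non-vanishing theorem $h^0(2K_X)>0$ holds in every dimension, whereas his bound for birationality grows with the dimension.

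This leads to the following problem, for which we know no solution in the literature. Does one weight serve for all ball quotients of all dimensions and, if so, which is the smallest? Our main result answers both questions.

\begin{thm}\label{main}
Let $X$ be a ball quotient of dimension $n\geq 1$.
\begin{itemize}
\item[(1)] For every $m\geq 3$, the system $|mK_X|$ is base point free.
\item[(2)] For every $m\geq 3$, the morphism $\varphi_{m,X}$ is birational onto its image.
\item[(3)] For every $m\geq 7$, the divisor $mK_X$ is very ample.
\end{itemize}
\end{thm}

Hwang--To \cite{HT99} and Yeung \cite{Yeu00} gave criteria for very ampleness in terms of the injectivity radius. These are very effective on deep coverings of a given $X$. Bounds that hold for every lattice come from general results on adjoint systems, and they depend on $n$. The theorem of Angehrn--Siu \cite{AS95} gives a quadratic bound. Han \cite{Han26} recently proved
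$$r_s(X)\leq 1+\lceil C_0n+3\sqrt{2\mathrm{e}n}\rceil,\qquad C_0=1.776\ldots,$$
for all varieties whose canonical divisor is Cartier, nef and big. Fujita's freeness conjecture, proved in \cite{OAI26}, implies that $|(n+2)K_X|$ is free, and that $|2K_X|$ is free if $K_X$ is divisible by $n+1$ in ${\rm Pic}(X)$. It does not address birationality.

The constant in Theorem \ref{main}(2) cannot be lowered.

\begin{eg}\label{example}
A curve of genus $2$ is a ball quotient whose bicanonical map has degree $2$. Hence
$$\max\{r_s(X)\mid X\text{ is a ball quotient}\}=3.$$
Even if curves are excluded, weight $1$ does not suffice, since Mumford's fake projective plane \cite{Mum79} has $p_g=0$.
\end{eg}

We do not determine whether weight $2$ always suffices when $n\geq 2$, and we do not claim that the number $7$ is optimal. Weight $2$ is enough in the following case. The divisibility hypothesis holds, for instance, when $\Gamma$ lifts to $SU(1,n)$.

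\begin{thm}\label{divisible}
Let $X$ be a ball quotient of dimension $n\geq 2$ such that $K_X\equiv (n+1)L$ for an integral divisor $L$. Then $|2K_X|$ is base point free, and $mK_X$ is very ample for $m\geq 5$. If moreover $|\chi(\OO_X)|\geq 2$, then $r_s(X)\leq 2$.
\end{thm}

The method also applies in higher rank. Let $\mathbb{D}_{p,q}$ be the bounded symmetric domain of $PU(p,q)$, where $1\leq p\leq q$. It has rank $p$ and dimension $pq$, and $\mathbb{D}_{1,n}=\mathbb{B}^n$.

\begin{thm}\label{rank}
Let $X=\Gamma\backslash\mathbb{D}_{p,q}$, where $\Gamma\subset PU(p,q)$ is a torsion-free cocompact lattice. Then $|mK_X|$ is base point free for $m\geq 3+\log p$, and $mK_X$ is very ample for $m\geq 7+2\lceil\log p\rceil$.
\end{thm}

All three theorems rest on the next result. We say that an effective $\bQ$-divisor $\Delta$ \emph{marks} a point $x$ if $(X,\Delta)$ is lc near $x$ and $\{x\}$ is an lc center. Put $e_0=1$ and $e_d=(1+1/d)^d$ for $d\geq 1$.

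\begin{thm}\label{key}
Let $H$ be an ample divisor on a smooth projective $n$-fold $X$. Let $w_1,\dots,w_n$ and $\gamma$ be positive rational numbers with $w_1+\dots+w_n<\gamma$.
\begin{itemize}
\item[(1)] Let $x\in X$. Assume that $w_1\cdots w_d\,(H^d\cdot Z)\geq 1$ for every subvariety $Z\ni x$ of dimension $d\geq 1$. Then $x$ is marked by some $\Delta\sim_\bQ cH$ with $c<\gamma$.
\item[(2)] Let $n\geq 2$. Assume that $w_1\cdots w_d\,(H^d\cdot Z)\geq e_d$ for every subvariety $Z$ of dimension $d\geq 2$. Assume also that only finitely many curves $C\subset X$ satisfy both
$$w_1(H\cdot C)<2\quad\text{and}\quad 2g(C)-2<(K_X+\gamma H)\cdot C,$$
where $g(C)$ is the geometric genus. Then there is a countable union of proper subvarieties outside which any two points are marked by one divisor $\Delta\sim_\bQ cH$ with $c<\gamma$.
\end{itemize}
\end{thm}

Here is an outline of the argument. Characteristic classes show that a $d$-dimensional subvariety of a ball quotient has canonical degree at least $(n+1)^{d-1}$. For curves this bound is only $1$. So we need a criterion in which subvarieties of large degree compensate for curves of small degree, and this is the role of Theorem \ref{key}.

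As in \cite{AS95,Kol97}, we cut down lc centers one after another and compare $x$ with a general point. However, we keep all bases of the linear systems used along the way, and we estimate the total cost only once, on a degeneration of $X$ to a cone. Divisors attached to bases come from Fujita--Odaka \cite{FO18} and Blum--Jonsson \cite{BJ20}. Their successive refinement follows Abban--Zhuang \cite{AZ22}, and the degeneration is modelled on arguments in K-stability such as \cite{BLZ22}.

With all $w_i=1$, Theorem \ref{key}(1) implies Fujita's freeness conjecture. That result is due to \cite{OAI26}, where bases and valuations are used in a different minimization problem. The optimal value of $\sum w_i$ is a sum of ratios of successive degrees, of the same shape as in the local inequality of Demailly--Pham \cite{DP14}.

\section{Preliminary}

\subsection{Pairs and lc centers}
All boundaries are effective $\bQ$-divisors. For a prime divisor $E$ over a smooth variety $X$ and $v=\ord_E$, we write $A(v)$ for the log discrepancy over $X$. The valuation $v$ is an \emph{lc place} of $(X,\Delta)$ if $v(\Delta)=A(v)$. Its center is an \emph{lc center} if the pair is lc at the generic point of that center. We use three known results.

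\begin{thm}[\cite{Kaw07}]\label{inversion}
Let $(Y,S+B)$ be a normal pair, where $S$ is reduced and has no component in common with $B$. Then $(Y,S+B)$ is lc near $S$ if and only if the normalization of $S$, equipped with the different of $B$, is lc.
\end{thm}

\begin{thm}[{a special case of \cite[Theorem 11.1]{Fuj11}}]\label{vanishing}
Let $X$ be smooth and projective, and let $\Delta$ mark every point of a finite set $\Sigma$. If $M$ is a Cartier divisor and $M-K_X-\Delta$ is ample, then $H^0(X,M)\to H^0(\Sigma,M|_\Sigma)$ is surjective.
\end{thm}

\begin{thm}[subadjunction, see \cite{FH23}]\label{subadj}
If a curve $C$ on a smooth projective variety $X$ is an lc center of $(X,\Delta)$, then $2g(C)-2\leq (K_X+\Delta)\cdot C$.
\end{thm}

\subsection{Initial forms and adapted bases}
Let $v$ be a discrete valuation of a field $F\supset\bC$, trivial on $\bC$. The graded ring $\bigoplus_m\{v\geq m\}/\{v>m\}$ is a domain. We denote its fraction field by $F_v$. For $f\neq 0$, let $\ini_v f\in F_v$ be the class of $f$ in degree $v(f)$.

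\begin{lemma}\label{trdeg}
If $f_1,\dots,f_r\in F^*$ are algebraically dependent over $\bC$, then so are $\ini_vf_1,\dots,\ini_vf_r$.
\end{lemma}

\begin{proof}
In a polynomial relation among the $f_i$, keep the monomials of least value.
\end{proof}

A basis of a finite-dimensional vector space $V$ is \emph{adapted} to a filtration if every step of the filtration is spanned by basis vectors. Any two filtrations have a common adapted basis. If $V\subset F$, a basis adapted to the subspaces $V\cap\{v\geq m\}$ is called \emph{$v$-adapted}. Equivalently, its initial forms are linearly independent. The sum of the values of $v$ on a basis is maximal exactly for the $v$-adapted bases.

\begin{lemma}\label{count}
Let $V\subset\bC[[z_1,\dots,z_d]]$ have dimension $N$, and let $\omega$ be the monomial valuation with $\omega(z_i)=w_i>0$. A basis $g_1,\dots,g_N$ adapted to $\omega$ satisfies
$$\sum_i\omega(g_i)\geq \frac{d}{d+1}\,N\,(d!\,N\,w_1\cdots w_d)^{1/d}-\frac N2(w_1+\dots+w_d).$$
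\end{lemma}

\begin{proof}
Refine $\omega$ to a monomial order and choose a basis with distinct leading exponents $u_1,\dots,u_N\in\bZ_{\geq0}^d$. The union of the cubes $u_i+[0,1]^d$ has volume $N$. The integral of $\ell(y)=\sum w_iy_i$ over it equals $\sum\ell(u_i)+\frac N2\sum w_i$. Among subsets of the positive orthant of volume $N$, this integral is least for the simplex $\{\ell\leq T\}$ with $T^d=d!\,N\,w_1\cdots w_d$. There it equals $\frac d{d+1}NT$.
\end{proof}

\subsection{Extracting lc places}

\begin{lemma}\label{extract}
Let $U=\Spec R$ be a smooth variety, let $(U,D)$ be lc, and let $v=\ord_E$ be an lc place with center $Z$. Set $\fa_m=\{f\in R\mid v(f)\geq m\}$. Then $\bigoplus_{m\geq0}\fa_m$ is a finitely generated $R$-algebra. Its $\Proj$ is a normal variety $\mu:Y\to U$, isomorphic to $U$ over $U\setminus Z$, and $\mu^{-1}(Z)$ is the prime divisor $E$.
\end{lemma}

\begin{proof}
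We may assume that $E$ is exceptional. For small rational $\delta>0$, the pair $(U,(1-\delta)D)$ is klt and $E$ has log discrepancy less than $1$. By \cite[Corollary 1.4.3]{BCHM10}, there is a $\bQ$-factorial projective model $Y'\to U$ whose only exceptional divisor is $E$. Let $B'$ be the crepant boundary on $Y'$. For small rational $\delta'>0$, the pair $(Y',B'-\delta'E)$ is klt, and its log canonical divisor is $\bQ$-linearly equivalent to $-\delta'E$ over $U$. Finite generation follows from \cite[Theorem 1.2]{BCHM10}.

The algebra is integrally closed, so $Y$ is normal. For sufficiently divisible $m$ we have $\fa_{ml}=\fa_m^l$ for all $l$, and $Y$ is the blow-up of $\fa_m$. The reduction of its exceptional Cartier divisor is $\Proj\bigoplus_l\fa_{ml}/\fa_{ml+1}$. This is irreducible and is the center of $v$ on $Y$, so it is $E$.
\end{proof}

\begin{lemma}\label{adjacent}
Let $X$ be smooth, let $(X,D)$ be lc near $x$, and let $E$ be an lc place with center $Z\ni x$. Let $G$ be an effective divisor not containing $Z$. Assume that, for every $\delta>0$, the pair $(X,D+\delta G)$ is not lc at $x$. Then on some log resolution of $(X,D+G)$, over a neighborhood of $x$, there are an lc place $E'$ of $(X,D)$ with $\ord_{E'}G>0$ and a component of $E\cap E'$ whose image contains $x$.
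\end{lemma}

\begin{proof}
Replace $X$ by an affine neighborhood of $x$ on which the pair is lc. Take $\mu:Y\to X$ from Lemma \ref{extract}, and write $K_Y+E+D_Y=\mu^*(K_X+D)$, so that $D_Y\geq0$. Let $W$ be a log resolution dominating $Y$. Let $E+D_W$ be the crepant boundary on $W$, and let $G_W$ be the pullback of $G$.

Suppose that the conclusion fails on $W$. After shrinking $X$ around $x$, no component of $G_W$ having coefficient $1$ in $D_W$ meets $E$. Hence $(D_W+\delta G_W)|_E$ has coefficients at most $1$ for small $\delta>0$. This divisor has simple normal crossing support and is the crepant pullback of the different of $D_Y+\delta\mu^*G$. By Theorem \ref{inversion}, the pair $(Y,E+D_Y+\delta\mu^*G)$ is lc near $E\supset\mu^{-1}(x)$. Thus $(X,D+\delta G)$ is lc at $x$, a contradiction.
\end{proof}

\section{Zero-dimensional lc centers--The proof of Theorem \ref{key}}

Write $|w|=w_1+\dots+w_n$. Fix a point $x\in X$ and a trivialization of $\OO_X(H)$ near $x$, so that sections of multiples of $H$ become elements of $\OO_{X,x}$.

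\medskip
\emph{Step 1.} Towers at $x$.

Consider triples $(k_j,V_j,\lambda_j)$ for $0\leq j<s$, where $V_j\subset H^0(X,k_jH)$ is a subspace of dimension $N_j$ and $\lambda_j\in\bQ_{\geq0}$. A choice $\bb=(b_j)$ of bases of the $V_j$ gives a divisor
$$D(\bb)=\sum_j\lambda_j\sum_{f\in b_j}\dv(f)\ \sim_\bQ\ \Big(\sum_jc_j\Big)H,\qquad c_j:=\lambda_jk_jN_j.$$
A \emph{tower} of length $s\geq1$ consists of such triples, a chain of subvarieties
$$X=Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_s\ni x,\qquad d_j:=\dim Z_j,$$
and a divisorial valuation $v$ with center $Z_s$, subject to three conditions:
\begin{itemize}
\item[(T1)] for $j<s$, the restriction $V_j\to H^0(Z_j,k_jH)$ is an isomorphism and $N_j\geq2$;
\item[(T2)] for every choice $\bb$ of $v$-adapted bases, $(X,D(\bb))$ is lc near $x$ and $v$ is an lc place of it;
\item[(T3)] for $j\leq s$, the subfield $F_j\subset\bC(X)_v$ generated by $\bC(Z_s)$ and by the initial forms of the elements of $V_j,\dots,V_{s-1}$ has transcendence degree at most $d_j$.
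\end{itemize}

In an algebraic family of divisors, the lc threshold at $x$ takes only finitely many values. This follows from generic log resolution and Noetherian induction. In particular its minimum is attained.

Given $(k_0,V_0)$ satisfying (T1), let $\lambda_0$ be the least lc threshold at $x$ of $\sum_{f\in b_0}\dv(f)$, taken over all bases $b_0$. It is finite, since some element of $V_0\setminus\{0\}$ vanishes at $x$. Let $v$ be an lc place computing it, with center $Z_1\ni x$. A $v$-adapted basis has at least the same total value under $v$ as the minimizing basis, so (T2) holds. Condition (T3) is automatic. This gives a tower of length $1$.

\medskip
\emph{Step 2.} Extending a tower.

Suppose that a tower of length $s$ has $d_s>0$, and let $(k_s,V_s)$ be any pair satisfying (T1) for $Z_s$. We construct $\lambda_s$, $Z_{s+1}$ and a valuation $v'$ which, with the old data, form a tower of length $s+1$.

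Write $v=\ord_E$. By (T1), $v$ is zero on $V_s\setminus\{0\}$. Let $\lambda_s$ be the least lc threshold at $x$ of $G=\sum_{f\in b_s}\dv(f)$ with respect to $(X,D(\bb))$, taken over all $v$-adapted $\bb$ and all bases $b_s$ of $V_s$. It is a finite non-negative rational number. Fix $\bb$ and $b_s$ attaining it, and put $D^*=D(\bb)+\lambda_sG$.

Lemma \ref{adjacent}, applied to $D^*$, $E$ and $G$, provides an lc place $E'$ and a component $T$ of $E\cap E'$. Let $Z_{s+1}$ be the image of $T$. It contains $x$ and lies in $Z_s\cap G$, so $Z_{s+1}\subsetneq Z_s$.

Let $y_1,y_2$ be equations of $E,E'$ at the generic point of $T$. For $0\neq f\in V_j$ with $j\leq s$, write
$$f=y_1^{a}(y_2^{b}h+y_1h'),$$
where $h$ is a unit and $h'$ is regular at that point. The pair $(a,b)$ is the value of a rank two valuation, so it takes finitely many values on these spaces. Choose an integer $M$ larger than every $b$ that occurs. Let $v'$ be the monomial valuation along $T$ with $v'(y_1)=M$ and $v'(y_2)=1$. It is a divisorial lc place of $(X,D^*)$ with center $Z_{s+1}$, and
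\begin{equation}\label{initial}
v'(f)=Ma+b,\qquad \ini_{v'}f=h|_T\,y_1^ay_2^b\in\bC(T)(y_1,y_2)=\bC(X)_{v'}.
\end{equation}

On each $V_j$, the filtration by $v'$ therefore refines the filtration by $v$. So a choice $\bb'$ of $v'$-adapted bases of $V_0,\dots,V_s$ is also $v$-adapted, and $(X,D(\bb'))$ is lc near $x$ by the definition of $\lambda_s$. Moreover $v'(D(\bb'))\geq v'(D^*)=A(v')$, and equality holds because the pair is lc. This proves (T2).

For (T3), let $u$ be the Gauss extension of $\ord_T$ from $\bC(E)$ to $\bC(X)_v=\bC(E)(y_1)$, with $u(y_1)=0$. By \eqref{initial}, $\ini_{v'}f=\ini_u(\ini_vf)$ on each $V_j$. The $v$-initial forms of $V_s$ lie in $\bC(Z_s)$. Every non-zero element of $\bC(Z_{s+1})$ is the $u$-initial form of a unit of $\OO_{Z_s,Z_{s+1}}$. Thus, for $j\leq s$, the new $j$-th field is generated by $u$-initial forms of elements of $F_j$. Lemma \ref{trdeg} gives (T3).

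After at most $n$ stages we obtain a tower with $Z_s=\{x\}$, which we call \emph{complete}.

\medskip
\emph{Step 3.} Degeneration of a complete tower.

Let $U=\Spec R$ be a neighborhood of $x$ on which $H$ is trivialized and one of the pairs in (T2) is lc. With $\fa_m$ as in Lemma \ref{extract}, and $\fa_m=R$ for $m\leq0$, set
$$\mathcal R=\bigoplus_{m\in\bZ}\fa_mt^{-m},\qquad \mathcal X=\Spec\mathcal R,\qquad X_0=\{t=0\}.$$
Let $\tilde v$ be the Gauss extension of $v$ with $\tilde v(t)=1$. Then $\mathcal R=R[t^{\pm1}]\cap\{\tilde v\geq0\}$, so $\mathcal X$ is a normal variety. The ring $\mathcal R/(t)=\bigoplus_{m\geq 0}\fa_m/\fa_{m+1}$ is a domain. Hence $X_0$ is a prime Cartier divisor, with valuation $\tilde v$ and function field $\bC(X)_v$.

Give $\fa_mt^{-m}$ degree $m$. This defines a $\bC^*$-action on $\mathcal X$. Since $\fa_0/\fa_1=\bC$, there is a point $o\in X_0$ with $\lim_{\tau\to0}\tau\cdot P=o$ for every $P\in X_0$.

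The morphism $\rho:\mathcal X\to U\times\bA^1$ is an isomorphism where $t\neq0$ and sends $X_0$ to $(x,0)$. Since $\tilde v$ has log discrepancy $A(v)+1$, we have $K_{\mathcal X}=\rho^*K_{U\times\bA^1}+A(v)X_0$. For $0\neq f\in R$ put $\tilde f=ft^{-v(f)}$, so that $\tilde f|_{X_0}=\ini_vf$. For $v$-adapted $\bb$, let $\tilde D(\bb)$ be obtained from $D(\bb)$ by replacing each $f$ with $\tilde f$. Since $v(D(\bb))=A(v)$,
$$K_{\mathcal X}+X_0+\tilde D(\bb)=\rho^*\big(K_{U\times\bA^1}+U\times\{0\}+D(\bb)\times\bA^1\big).$$
By (T2), it follows that
\begin{equation}\label{homog}
(\mathcal X,X_0+\tilde D(\bb))\ \text{ is lc near }X_0.
\end{equation}

Fix one $v$-adapted basis of each $V_j$, and let $\tilde V_j\subset\mathcal R$ be the span of the corresponding elements $\tilde f$. It is a graded space of dimension $N_j$, and restriction to $X_0$ embeds it in $F_j$. Every homogeneous basis of $\tilde V_j$ comes from a $v$-adapted basis of $V_j$.

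Choose a transcendence basis of $F_{s-1}$, and extend it successively to $F_{s-2},\dots,F_0$ and $\bC(X_0)$. By (T3), we get $z_1,\dots,z_n$ such that every element of $F_j$ is algebraic over $\bC(z_1,\dots,z_{d_j})$. At a general point $P\in X_0$, the functions $z_i-z_i(P)$ are local coordinates. Elements of $F_j$ are killed by $\partial/\partial z_i$ for $i>d_j$. Hence $\tilde V_j|_{X_0}$ consists of power series in the first $d_j$ coordinates. Let $\omega$ be the monomial valuation at $P$ with weights $w_1,\dots,w_n$. Its log discrepancy over $X_0$ is $|w|$.

Choose a basis $(g_{ji})_i$ of $\tilde V_j$ adapted both to $\omega$ and to the increasing filtration by degree. Let $m_{ji}$ be the top degree of $g_{ji}$. The top-degree components of the $g_{ji}$ form a homogeneous basis of $\tilde V_j$. The functions
$$g_{ji,\tau}(Q)=\tau^{m_{ji}}g_{ji}(\tau^{-1}\cdot Q)\qquad(Q\in\mathcal X)$$
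are polynomial in $\tau$ and specialize to these components at $\tau=0$. Put $\Theta_\tau=\sum_j\lambda_j\sum_i\dv(g_{ji,\tau})$.

By \eqref{homog}, $(\mathcal X,X_0+\Theta_0)$ is lc near $o$. Apply Theorem \ref{inversion} to the fiber $\tau=0$ of $\mathcal X\times\bA^1$. The total pair is then lc on a neighborhood of $(o,0)$, and so is its general fiber. The curve $\tau\mapsto(\tau\cdot P,\tau)$ passes through $(o,0)$. Thus $(\mathcal X,X_0+\Theta_\tau)$ is lc at $\tau\cdot P$ for general $\tau$. Translating by $\tau^{-1}$, we see that $(\mathcal X,X_0+\Theta_1)$ is lc at $P$. By adjunction, $(X_0,\Theta_1|_{X_0})$ is lc at $P$. Therefore
\begin{equation}\label{basic}
\sum_j\lambda_j\sum_i\omega(g_{ji}|_{X_0})\leq|w|.
\end{equation}

Fix $\epsilon>0$, small in terms of $|w|$ and $\gamma$. The integer $k_j$ is chosen after $Z_j$ is known. So from now on we may require that $H^0(X,k_jH)\to H^0(Z_j,k_jH)$ is surjective and that
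$$k_j\geq1/\epsilon,\qquad d_j!\,N_j\geq\big((1-\epsilon)k_j\big)^{d_j}(H^{d_j}\cdot Z_j).$$
Set
$$\theta_j=\frac{d_j}{d_j+1}\big(w_1\cdots w_{d_j}\,(H^{d_j}\cdot Z_j)\big)^{1/d_j}.$$
All terms in \eqref{basic} are non-negative. By Lemma \ref{count}, every subset $J\subset\{0,\dots,s-1\}$ satisfies
\begin{equation}\label{cost}
\sum_{j\in J}c_j\big((1-\epsilon)\theta_j-\epsilon|w|\big)\leq|w|.
\end{equation}

\medskip
\emph{Step 4.} Proof of Statement (1).

Replace $H$ by a multiple, and divide $\gamma$ and the $w_i$ by the same factor. We may then assume that $H$ is very ample. Choose $\sigma\in H^0(X,H)$ with $\sigma(x)\neq0$. We build a complete tower with a particular choice of the spaces $V_j$.

Let $h_j(l)$ be the rank of $H^0(X,lH)\to H^0(Z_j,lH)$. Take $k_j$ so large that, in addition to the requirements above,
$$\sum_{l=0}^{k_j-1}h_j(l)\geq(1-\epsilon)\frac{k_jN_j}{d_j+1}.$$
The images of the spaces $\sigma^iH^0(X,(k_j-i)H)$ filter $H^0(Z_j,k_jH)$ and have dimensions $h_j(k_j-i)$. Take an adapted basis, lift each vector to the smallest of these spaces from which it comes, and let $V_j$ be the span of the lifts.

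Once the tower is complete, choose bases $\bb$ adapted both to $v$ and to divisibility by powers of $\sigma$. Then $\prod_{f\in b_j}f$ is divisible by $\sigma$ at least $\sum_{l<k_j}h_j(l)$ times. Remove the corresponding multiple of $\dv(\sigma)$ from $D(\bb)$. This changes nothing near $x$. So the resulting effective divisor $\Delta\sim_\bQ cH$ marks $x$, and
$$c\leq\sum_jc_j\Big(1-\frac{1-\epsilon}{d_j+1}\Big)\leq(1+\epsilon)\sum_jc_j\frac{d_j}{d_j+1}.$$
By hypothesis, $\theta_j\geq d_j/(d_j+1)\geq1/2$. Hence \eqref{cost} gives
$$c\leq\frac{(1+\epsilon)|w|}{1-\epsilon-2\epsilon|w|}<\gamma .$$

\medskip
\emph{Step 5.} Proof of Statement (2).

Choose a countable algebraically closed field $\Bbbk\subset\bC$ over which $X$, $H$ and the finitely many curves of the hypothesis are defined. Let $x,y$ lie outside all proper subvarieties defined over $\Bbbk$. Each of them gives an embedding of $\Bbbk(X)$ into $\bC$.

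For every $k$, choose an ordered basis of $H^0(X,kH)$, and let $T_k\subset\bC$ be the family of its coordinates in a basis defined over $\Bbbk$. Make these choices so that all the $T_k$ together are algebraically independent over $\Bbbk(x,y)$. All the fields involved are countable. So there is an automorphism $\alpha$ of $\bC$ which fixes $\Bbbk$ and every $T_k$ pointwise and sends $x$ to $y$.

We build a complete tower at $x$ in which $V_j$ is spanned by the first $N_j$ vectors of the chosen basis of $H^0(X,k_jH)$. This is possible for the following reason. The variety $Z_j$ is defined over a finitely generated extension $\Bbbk'$ of $\Bbbk$. Since $\Bbbk'$ has finite transcendence degree over $\Bbbk$, all but finitely many $T_k$ are algebraically independent over $\Bbbk'$. For large $k$, condition (T1) is the non-vanishing of a non-zero polynomial in $T_k$ with coefficients in $\Bbbk'$. So it holds for all large $k$.

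The automorphism $\alpha$ preserves each $V_j$. It therefore carries $v$ to a valuation $v^\alpha$, centered at $y$, which satisfies (T2) at $y$ for the same triples $(k_j,V_j,\lambda_j)$. Choose $\bb$ adapted to both $v$ and $v^\alpha$. Then $D(\bb)$ marks both $x$ and $y$. It remains to show that $\sum_jc_j<\gamma$.

If $d_j\geq2$, then $\theta_j\geq1$ by hypothesis. By \eqref{cost},
$$c':=\sum_{d_j\geq2}c_j\leq\frac{|w|}{1-\epsilon-\epsilon|w|}<\gamma .$$
We are done unless $C=Z_{s-1}$ is a curve. In that case $s\geq2$, because $n\geq 2$. The tower of length $s-1$ reached on the way exhibits $C$ as an lc center of a divisor $\bQ$-linearly equivalent to $c'H$. Theorem \ref{subadj} gives $2g(C)-2<(K_X+\gamma H)\cdot C$. Since $C$ passes through $x$, it is not one of the finitely many excluded curves. Hence $w_1(H\cdot C)\geq2$, that is, $\theta_{s-1}\geq1$. Now \eqref{cost}, applied to all indices, gives $\sum_jc_j<\gamma$. This proves Theorem \ref{key}. \qed

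\section{The proof of Theorems \ref{main}, \ref{divisible} and \ref{rank}}

We begin with a lower bound for the degrees of subvarieties. It does not require $\Gamma$ to lift to $SU(p,q)$.

\begin{lemma}\label{degree}
Let $X=\Gamma\backslash\mathbb{D}_{p,q}$ be as in Theorem \ref{rank}, and put $N=p+q$. Every subvariety $Z\subset X$ of dimension $d\geq1$ satisfies
$$K_X^d\cdot Z\geq\prod_{i=2}^d\max\{i,N\}.$$
In particular, $K_X^d\cdot Z\geq(n+1)^{d-1}$ on a ball quotient of dimension $n$.
\end{lemma}

\begin{proof}
View $\mathbb{D}=\mathbb{D}_{p,q}$ as the set of positive definite $p$-planes in a Hermitian space $\bC^N$ of signature $(p,q)$. Let $0\to S\to\bC^N\otimes\OO\to Q\to0$ be the tautological sequence. The invariant metric on $S$ is Griffiths semipositive, and $K_{\mathbb{D}}=(\det S)^{\otimes N}$.

Consider the projective manifold $\pi:W=\Gamma\backslash(\mathbb{D}\times\bP^{N-1})\to X$, where $\bP^{N-1}$ is the space of lines in $\bC^N$. Scalars act trivially on the tensor product of the tautological sequence with $\OO_{\bP^{N-1}}(1)$. So it descends to a sequence
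$$0\to\mathcal S\to\mathcal E\to\mathcal Q\to0$$
of vector bundles on $W$. Put $\xi=c_1(T_{W/X})/N$.

A metric on $K_{W/X}$ induces a metric on the pullback of $\OO(1)$ to $\mathbb{D}\times\bP^{N-1}$. Together with the trivial connection on $\bC^N$, this gives a connection on $\mathcal E$ whose curvature is a multiple of the identity. Thus $c(\mathcal E)=(1+\xi)^N$ in rational cohomology. The Euler sequence $0\to\OO_W\to\mathcal E\to T_{W/X}\to0$ yields
\begin{equation}\label{euler}
\xi^N=0,\qquad c_{N-1}(T_{W/X})=N\xi^{N-1}.
\end{equation}

The Chern classes of the $\bQ$-twisted bundle $\mathcal S\langle-\xi\rangle$ are represented by the invariant Chern forms of $S$. Hence its Schur class of shape $\mu$ is $\pi^*\sigma_\mu$ for a class $\sigma_\mu$ on $X$, and $c_1(K_X)=N\sigma_{(1)}$. These classes have three properties.

First, $c(\mathcal S\langle-\xi\rangle)\,c(\mathcal Q\langle-\xi\rangle)=1$. As on a Grassmannian, $\sigma_\mu$ therefore vanishes unless $\mu$ fits in a $p\times q$ rectangle.

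Second, $\mathcal S\langle-\xi\rangle$ is nef, since $S$ is Griffiths semipositive. Schur classes of nef bundles have non-negative degree on subvarieties, by Fulton--Lazarsfeld \cite[Section 8.3]{Laz04}. The same holds for $\bQ$-twists, by passing to a finite cover on which the twist is integral. Applying this to a subvariety of $W$ which is generically finite over $Z$, we get $\sigma_\mu\cdot Z\geq0$ when $|\mu|=d$.

Third, by \eqref{euler},
$$N\,(\sigma_\mu\cdot Z)=s_\mu(\mathcal S)\cdot c_{N-1}(T_{W/X})\cdot\pi^{-1}(Z)\in\bZ .$$

Now $\sigma_{(1)}^d=\sum_{|\mu|=d}f^\mu\sigma_\mu$, where $f^\mu$ is the number of standard tableaux of shape $\mu$. Since $K_X$ is ample, some $\mu$ has $\sigma_\mu\cdot Z>0$. For this $\mu$ we have $\sigma_\mu\cdot Z\geq1/N$, and so $K_X^d\cdot Z\geq N^{d-1}f^\mu$.

Remove the boxes of $\mu$ one corner at a time. The hook in $\mu$ of the $i$-th removed box lies among the first $i$ removed boxes. It also has length less than $N$. The hook length formula gives $f^\mu\geq d!/\prod_{i=1}^d\min\{i,N\}$, and the lemma follows.
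\end{proof}

\begin{lemma}\label{genus2}
A ball quotient $X$ contains only finitely many curves $C$ with $g(C)\leq2$ and $K_X\cdot C=1$.
\end{lemma}

\begin{proof}
The universal cover of $X$ is bounded, so every map to $X$ from a smooth curve of genus at most $1$ is constant. Let $\mathcal M$ be the projective moduli space of stable maps to $X$ of genus $2$ and canonical degree $1$. The source of such a map has a component of geometric genus $2$. Any other components would form trees of contracted rational curves, which stability forbids. So the source is smooth, and $\mathcal M$ maps to the moduli space $M_2$ of smooth curves.

Since $M_2$ is affine \cite{Igu60}, the image of $\mathcal M$ is finite. On the other hand $\Omega_X$ is ample, so $H^0(f^*T_X)=0$ for every non-constant map $f$ from a smooth curve. Hence each of the finitely many sources has only finitely many maps to $X$ of degree $1$.
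\end{proof}

To obtain very ampleness, we multiply sections on a covering and take the trace. This is a non-abelian form of the multiplication of twisted sections used in \cite{Kol95,PP03}. We need the following theorem of Yeung.

\begin{thm}[\cite{Yeu00}]\label{yeung}
Every compact Hermitian locally symmetric manifold of non-compact type has a finite \'etale cover whose canonical divisor is very ample.
\end{thm}

\begin{lemma}\label{va}
Let $X$ be as in Theorem \ref{rank}, and let $a\geq2$ be an integer. Suppose that every point of $X$ is marked by some $\Delta\sim_\bQ\Delta'$ with $\Delta'\equiv cK_X$ and $c<a-1$. Then $|mK_X|$ is base point free for $m\geq a$, and $mK_X$ is very ample for $m\geq2a+1$.
\end{lemma}

\begin{proof}
The first assertion is Theorem \ref{vanishing}. Let $\pi:Y\to X$ be a cover as in Theorem \ref{yeung}, of degree $r$. If $\Delta$ marks $x$, then $\pi^*\Delta$ marks every point of $\pi^{-1}(x)$. By Theorem \ref{vanishing},
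\begin{equation}\label{orbit}
H^0(Y,bK_Y)\to H^0(\pi^{-1}(x),bK_Y)\ \text{ is onto for all }x\in X\text{ and }b\geq a.
\end{equation}
Let $\zeta\subset X$ be a subscheme of length $2$, and trivialize $K_X$ on it. The ring $B=\OO(\pi^{-1}\zeta)$ has dimension $2r$. Let $W_b\subset B$ be the image of $H^0(Y,bK_Y)$. By \eqref{orbit}, $\dim W_b\geq r$ for $b\geq a$. Also $\dim W_b\leq\dim W_{b+1}$, because $W_1$ contains a unit.

We claim that $\dim W_{b+1}>r$ for $b\geq a$. Otherwise both $W_b$ and $W_{b+1}$ restrict bijectively to the fiber over each point of $\zeta$. Take $x\in\zeta$ and $x_1\in\pi^{-1}(x)$. Let $f\in W_b$ be equal to $1$ at $x_1$ and to $0$ at the other points of $\pi^{-1}(x)$. For every $g\in W_1$ with $g(x_1)=0$, the product $fg\in W_{b+1}$ vanishes on $\pi^{-1}(x)$, and so $fg=0$.

If $\zeta$ is non-reduced, then $f$ is a unit on the component of $\pi^{-1}\zeta$ at $x_1$. If $\zeta=\{x,y\}$, then $f$ is non-zero at some point over $y$. In either case there is a length $2$ subscheme through $x_1$ on which all these $g$ vanish. This contradicts the very ampleness of $K_Y$ and proves the claim.

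Let $m\geq2a+1$, and suppose that a linear form $\ell\neq0$ on $\OO(\zeta)$ kills $H^0(X,mK_X)$. Since $|mK_X|$ is free, $\ell$ is not a multiple of the evaluation at a point. Hence $(f,g)\mapsto\ell(fg)$ is non-degenerate on $\OO(\zeta)$. As $\pi$ is \'etale, $(f,g)\mapsto\ell({\rm Tr}_\pi(fg))$ is non-degenerate on $B$. The trace of a section of $mK_Y$ is a section of $mK_X$, so $W_a$ and $W_{m-a}$ are orthogonal. But $\dim W_a+\dim W_{m-a}>2r$, a contradiction.
\end{proof}

We are ready to prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{rank}]
Put $n=pq$ and $N=p+q$. Take $w_1=1$, and $w_i=1/\max\{i,N\}$ for $i\geq2$. By Lemma \ref{degree}, the hypothesis of Theorem \ref{key}(1) holds for $H=K_X$ at every point.

If $n\leq N$, then $|w|\leq1+(N-1)/N<2$. If $n>N$, then
$$|w|<2+\sum_{i=N+1}^n\frac1i<2+\log\frac nN<2+\log p.$$
So we may take $\gamma=2+\lceil\log p\rceil$, and Lemma \ref{va} applies with $a=3+\lceil\log p\rceil$.
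\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Statements (1) and (3) are the case $p=1$ of Theorem \ref{rank}. Statement (2) is classical for curves, so let $n\geq2$. We apply Theorem \ref{key}(2) with $H=K_X$, $\gamma=2$ and
$$w_1=1,\qquad w_2=\frac{e_2}{n+1},\qquad w_d=\frac{e_d}{(n+1)e_{d-1}}\quad(3\leq d\leq n).$$
The numbers $e_d$ increase from $e_2=9/4$ to $\mathrm{e}$. Hence
$$|w|\leq1+\frac1{n+1}\Big(\frac94+(n-2)+\frac{\mathrm{e}-9/4}{9/4}\Big)<1+\frac{n+1/2}{n+1}<2.$$
For $d\geq2$ we have $w_1\cdots w_d=e_d/(n+1)^{d-1}$, so Lemma \ref{degree} gives the first hypothesis. A curve with $K_X\cdot C<2$ and $2g(C)-2<3K_X\cdot C$ has degree $1$ and genus at most $2$. So Lemma \ref{genus2} gives the second hypothesis.

Let $m\geq3$. By Theorem \ref{vanishing}, $\varphi_{m,X}$ separates any two distinct points outside a countable union $\Sigma$ of proper subvarieties. By (1), $\varphi_{m,X}$ is a finite morphism. Its fiber over a very general point of the image is disjoint from $\Sigma$, and is therefore a single point. Thus $\varphi_{m,X}$ has degree $1$.
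\end{proof}

\begin{proof}[Proof of Theorem \ref{divisible}]
Take $H=L$ and $\gamma=n+1$. Every subvariety has $L$-degree at least $1$, so Theorem \ref{key}(1) applies with all $w_i=1$. Lemma \ref{va}, with $a=2$, gives the assertions on freeness and very ampleness.

By Hirzebruch's proportionality theorem, $L^n=|\chi(\OO_X)|$. Suppose that this is at least $2$. Take $w_d=e_d/e_{d-1}$ for $d<n$, and $w_n=e_n/(2e_{n-1})$. Then $w_1=2$, and $w_1\cdots w_d\,(L^d\cdot Z)\geq e_d$ for every subvariety $Z$ of dimension $d\geq1$. Moreover
$$|w|=2+\sum_{d=2}^n\frac{e_d}{e_{d-1}}-\frac{e_n}{2e_{n-1}}<n+1+\frac{\mathrm{e}-2}{2}-\frac12<n+1 .$$
By Theorem \ref{key}(2) and Theorem \ref{vanishing}, $\varphi_{2,X}$ is birational, exactly as in the previous proof. Together with Theorem \ref{main}(2), this gives $r_s(X)\leq2$.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[AZ22]{AZ22} H. Abban and Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022), e15.

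\bibitem[AS95]{AS95} U. Angehrn and Y.-T. Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995), 291--308.

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[BJ20]{BJ20} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020), 107062.

\bibitem[BLZ22]{BLZ22} H. Blum, Y. Liu and C. Zhou, \emph{Optimal destabilization of K-unstable Fano varieties via stability thresholds}, Geom. Topol. 26 (2022), 2507--2564.

\bibitem[Bom73]{Bom73} E. Bombieri, \emph{Canonical models of surfaces of general type}, Publ. Math. IH\'ES 42 (1973), 171--219.

\bibitem[DP14]{DP14} J.-P. Demailly and H. H. Pham, \emph{A sharp lower bound for the log canonical threshold}, Acta Math. 212 (2014), 1--9.

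\bibitem[Fuj11]{Fuj11} O. Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. 47 (2011), 727--789.

\bibitem[FH23]{FH23} O. Fujino and K. Hashizume, \emph{Adjunction and inversion of adjunction}, Nagoya Math. J. 249 (2023), 119--147.

\bibitem[FO18]{FO18} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018), 511--521.

\bibitem[Han26]{Han26} J. Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

\bibitem[HT99]{HT99} J.-M. Hwang and W.-K. To, \emph{On Seshadri constants of canonical bundles of compact complex hyperbolic spaces}, Compositio Math. 118 (1999), 203--215.

\bibitem[Igu60]{Igu60} J. Igusa, \emph{Arithmetic variety of moduli for genus two}, Ann. of Math. 72 (1960), 612--649.

\bibitem[Kaw07]{Kaw07} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. 167 (2007), 129--133.

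\bibitem[Kol95]{Kol95} J. Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[Kol97]{Kol97} J. Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. 62, Part 1 (1997), 221--287.

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Mum79]{Mum79} D. Mumford, \emph{An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$}, Amer. J. Math. 101 (1979), 233--244.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Fujita's freeness conjecture}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[PP03]{PP03} G. Pareschi and M. Popa, \emph{Regularity on abelian varieties I}, J. Amer. Math. Soc. 16 (2003), 285--302.

\bibitem[Rei88]{Rei88} I. Reider, \emph{Vector bundles of rank $2$ and linear systems on algebraic surfaces}, Ann. of Math. 127 (1988), 309--316.

\bibitem[Yeu00]{Yeu00} S.-K. Yeung, \emph{Very ampleness of line bundles and canonical embedding of coverings of manifolds}, Compositio Math. 123 (2000), 209--223.

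\end{thebibliography}

\end{document}
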